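\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\tk}{\widetilde\kappa}

\begin{document}

\title{Short time diffusion determines the generic drum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat semigroup with Dirichlet boundary conditions on bounded plane domains with smooth boundary. We show that a generic domain, in the sense of Baire category, is determined up to congruence by its spectrum among all bounded open sets with smooth boundary. No convexity, symmetry or analyticity is assumed, and the domain may have holes.

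For a generic simply connected domain much less is needed. It is already determined by the coefficients of the short time expansion of the heat trace, although each of them is the integral of a local quantity.

The main step is an analysis of these coefficients which is uniform in their order.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In 1966 M.~Kac asked whether a plane domain can be recovered from the eigenvalues of its Dirichlet Laplacian \cite{Kac}. Gordon / Webb / Wolpert \cite{GWW} showed that in general it cannot. Their domains have corners, and for domains with smooth boundary the question is still open, see \cite{ABtE,DH}.

One response has been to strengthen the hypothesis. Two domains have the same spectrum precisely when their heat semigroups are intertwined by a unitary map. Arendt \cite{Are} proved that an intertwining \emph{order isomorphism} forces congruence. This principle was carried over to manifolds in \cite{ABtE}, to graphs by Keller / Lenz / Schmidt / Wirth \cite{KLSW}, who found that such an order isomorphism is a multiple of a unitary map, and to Dirichlet spaces in \cite{LSW}. It leaves open how often the order structure is really needed.

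For the spectrum alone, the positive results in the literature concern special smooth domains. The disc is determined by its spectrum \cite{Kac}. So are certain ovals, which Watanabe \cite{Wat} obtained as solutions of variational problems, and the ellipses of small eccentricity, by a theorem of Hezari / Zelditch \cite{HZ}. Zelditch \cite{Zel} showed that the spectrum separates the members of a generic class of analytic domains with a mirror symmetry. De Simoi / Kaloshin / Wei \cite{DKW} excluded isospectral deformations within the mirror symmetric domains near the disc.

Here we answer the question of Kac for generic smooth domains, that is, for all domains in a dense $G_\delta$ set of the $C^\infty$ topology. We show that
\begin{itemize}
\item the Dirichlet spectrum determines the generic smooth plane domain, of any connectivity, among all bounded open sets with smooth boundary (Theorem~\ref{main-spectrum}).
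\end{itemize}
The competitor is not assumed to be generic, or close to the given domain, or even connected.

Kac approached his question through the expansion of the heat trace for short times. Its coefficients, the heat invariants, are integrals of polynomials in the curvature of the boundary and its derivatives. They are known not to determine every smooth domain. Nevertheless we obtain that
\begin{itemize}
\item the heat invariants determine every boundary curve of the generic domain up to congruence (Theorem~\ref{main-invariants}), and hence
\item the heat invariants determine the generic simply connected domain (Corollary~\ref{simply-connected}).
\end{itemize}
We do not decide whether noncongruent isospectral smooth domains exist. If they do, they form a meager set.

The proof makes no use of billiards or of the wave trace. A category argument shows that a competitor of a generic domain can follow every small perturbation of that domain. We perturb the curvature by three waves with frequencies $\Lambda$, $2\Lambda$ and $3\Lambda$. The competitor must then carry three such waves as well. Their resonance forces them to overlap, and for an extremal choice of envelopes it forces them to concentrate at one point. At that point the curvature of the competitor and its second derivative can be read off.

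The waves have to be smaller than a high power of $1/\Lambda$. For this reason we detect their resonance in heat invariants whose order grows like $\log\Lambda$. This requires two results which may be useful elsewhere:
\begin{itemize}
\item bounds for all multilinear parts of the heat invariants, with the exact exponential rate in the order (Theorem~\ref{structure}),
\item a transfer of wave envelopes between domains with the same heat invariants (Theorem~\ref{transfer}).
\end{itemize}

Several ingredients come from earlier work. Melrose \cite{Mel} discovered that the leading terms of the heat invariants control all Sobolev norms of the curvature, see also \cite{OPS}. Extremal properties of heat invariants are used in \cite{Kac,Wat}. We work with the Riccati equation for the Dirichlet-to-Neumann operator as in \cite{LU} and with its expansion over a graph as in \cite{CS}. Expansions of spectral quantities in the height of a corrugated boundary are familiar from the Casimir effect \cite{EHGK}. The category argument rests on a theorem of Fort \cite{For}.

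The setting is described in Section~\ref{Setting}, and the heat invariants are analyzed in Section~\ref{Structure}. Section~\ref{Generic} specifies the generic set of domains. The three waves are studied in Section~\ref{Waves} and used in Section~\ref{Reading} to compare curvatures. The theorem on heat invariants is proven in Section~\ref{Diffusion}. In Section~\ref{Holes} we locate the holes with the help of the full spectrum. An appendix contains a heat kernel estimate needed there.

\section{Domains and their heat invariants}\label{Setting}In this section we fix the notation and write the heat invariants in terms of Fourier coefficients.
\medskip

\textbf{Domains.} Let $\OO$ be the set of nonempty bounded open subsets of $\R^2$ which have $C^\infty$ boundary and lie locally on one side of it. A \emph{domain} is a connected element of $\OO$. A basic neighborhood of $\Omega\in\OO$ consists of the sets whose boundary is the normal graph over $\partial\Omega$ of a function which is small in some $C^k$ norm. This makes $\OO$ a metrizable Baire space in which the domains form an open and closed subset. A set is \emph{residual} if it contains a dense $G_\delta$ set. Rigid motions may reverse orientation.

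We write $\kappa$ for the curvature of $\partial\Omega$, taken positive for a disc. Primes denote derivatives with respect to arclength $s$, and $D=-i\,d/ds$. The integral of $\kappa$ is $2\pi$ over an outer boundary curve and $-2\pi$ over the boundary of a hole. Objects belonging to a second set $\tO$ carry a tilde.
\medskip

\textbf{Prescribing the curvature.} A boundary curve $\Gamma$ with tangent angle $\vartheta$ satisfies the closing condition $\int e^{i\vartheta}ds=0$. Its linearization with respect to $\vartheta$ maps onto $\mathbb C$, as $\cos\vartheta$ and $\sin\vartheta$ are linearly independent. The implicit function theorem thus gives a two dimensional space $V$ of trigonometric polynomials of mean zero with the following property. For every uniformly small $f$ of mean zero there is $v\in V$ with $\|v\|\le C\|f\|_\infty$ such that $\kappa+f+v$ is the curvature of a closed curve near $\Gamma$ of the same length. We call $v$ the \emph{closing term}. In particular, the domains whose curvature is a trigonometric polynomial on each boundary curve are dense among all domains.
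\medskip

\textbf{Heat invariants.} Let $\Delta$ be the Dirichlet Laplacian of $\Omega$. As $t\to0$,
\[
\tr e^{t\Delta}\sim\frac{|\Omega|}{4\pi t}+\sum_{w\ge0}a_w\,t^{(w-1)/2}.
\]
The \emph{heat invariant} $a_w$ is the integral over $\partial\Omega$ of a universal polynomial in $\kappa,\kappa',\dots$ of weight $w$, where $\kappa^{(j)}$ has weight $j+1$, see \cite{SW,Smi}. In particular, $a_0=-|\partial\Omega|/(8\sqrt\pi)$.

\begin{definition}[Mate]
A set $\tO\in\OO$ is a \emph{mate} of $\Omega$ if $a_w(\tO)=a_w(\Omega)$ for all $w\ge0$.
\end{definition}

Isospectral sets are mates. We use the normalization $I_w=2^w\,\Gamma(\frac{w+1}2)\,a_w$. On a boundary curve of length $L$ we expand $\kappa=\sum\hat\kappa(\xi)e^{i\xi s}$ with $\xi\in\frac{2\pi}L\Z$. For $w\ge2$ we then have $I_w=\sum_{p=2}^wI_{w,p}$ with
\[
I_{w,p}=L\sum_{\xi_1+\dots+\xi_p=0}P_{w,p}(\xi_1,\dots,\xi_p)\,\hat\kappa(\xi_1)\cdots\hat\kappa(\xi_p).
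\]
Here and below, a summation over the boundary curves is understood. The function $P_{w,p}$ is a universal symmetric polynomial on the hyperplane $\sum\xi_j=0$, homogeneous of degree $w-p$. It vanishes if $w-p$ is odd, since the orientation of the boundary plays no role.

\section{Structure of the heat invariants}\label{Structure}

In this section we bound all the polynomials $P_{w,p}$ from above, and certain values of the quadratic and cubic ones from below. Put
\[
c_w=P_{w,2}(1,-1),\qquad d_w=P_{w,3}(0,1,-1),\qquad b_w=P_{w,3}(1,2,-3).
\]

\begin{theorem}\label{structure}
There is a constant $A$ with the following properties.
\begin{itemize}
\item[(a)] $|P_{w,p}(\xi)|\le w^{Ap}\big(\frac12\sum_j|\xi_j|\big)^{w-p}$ for $2\le p\le w$.
\item[(b)] $|c_w|\ge w^{-A}$ for even $w\ge2$, and $|d_w|\ge w^{-A}$ for odd $w\ge3$.
\item[(c)] $\limsup_{w\to\infty}|b_w|^{1/w}=3$.
\end{itemize}
\end{theorem}

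\begin{proof}[Proof of (a)]
Let $\NN_+$ and $\NN_-$ be the Dirichlet-to-Neumann operators of $k^2-\Delta$ for $\Omega$ and for its exterior, and let $\Pi$ be the Poisson operator of $\Omega$. The single layer operator is $(\NN_++\NN_-)^{-1}$. Hence the Dirichlet resolvent minus the free resolvent equals $-\Pi(\NN_++\NN_-)^{-1}\Pi^*$ on $\Omega$. Moreover $\Pi^*\Pi=\partial_{k^2}\NN_+$. Taking the Laplace transform of the heat trace, we obtain
\begin{equation}\label{resolvent}
-\tr\big((\NN_++\NN_-)^{-1}\partial_{k^2}\NN_+\big)\sim\sum_{w\ge0}2^{-w}I_w\,k^{-w-1},\qquad k\to\infty.
\end{equation}
The operators $\NN_\pm$ are classical pseudodifferential operators with parameter $k$, and the expansion is found by integrating the homogeneous components of the symbol, see \cite{BFK}. Let $y$ be the distance to the boundary and $J=1-y\kappa$. Factoring $k^2-\Delta$ as in \cite{LU} shows that the symbol of $\NN_+$ is the value at $y=0$ of the solution of
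\begin{equation}\label{riccati}
\NN^2-\partial_y\NN+\kappa J^{-1}\NN=k^2+(J^{-1}D)^2
\end{equation}
with positive principal symbol. For $\NN_-$ one replaces $\kappa$ by $-\kappa$.

We solve \eqref{riccati} in powers of $\kappa$. Write $\NN=\mu+\NN_1+\NN_2+\cdots$, where $\mu=\sqrt{k^2+D^2}$ and $\NN_p$ is $p$-linear in $\kappa$. Then
\begin{equation}\label{recursion}
\mu\NN_p+\NN_p\mu-\partial_y\NN_p
=y^p\sum_{a=0}^p\kappa^aD\kappa^{p-a}D-\sum_{a=1}^{p-1}\NN_a\NN_{p-a}-\sum_{a=1}^py^{a-1}\kappa^a\NN_{p-a},
\end{equation}
where $\NN_0=\mu$. Replace the $p$ factors $\kappa$, from right to left, by $e^{i\xi_1s},\dots,e^{i\xi_ps}$, and put $\eta_j=\eta_0+\xi_1+\dots+\xi_j$. Each term then maps $e^{i\eta_0s}$ to a multiple of $e^{i\eta_ps}$. We call the factor its \emph{kernel}. On kernels, the left hand side of \eqref{recursion} acts as $\mu_0+\mu_p-\partial_y$ with $\mu_j=\sqrt{k^2+\eta_j^2}$. So there is a unique solution $n_p$ which is a polynomial in $y$, and its degree is at most $p$. Taylor expansion in the $\xi_j$ turns products of kernels into the composition formula for symbols. The Taylor series of $n_p$ is therefore the $p$-linear part of the symbol of $\NN$.

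Fix $w\ge p$. Let $q\in\R$ and $\langle q\rangle=\sqrt{1+q^2}$, and allow complex arguments with
\[
|\eta_j-q|\le1-1/w,\qquad|k^2-1|\le c\langle q\rangle^2/w,
\]
where $c$ is a small absolute constant. Then $\re\mu_j^2\ge c\langle q\rangle^2/w$, and thus
\[
\re\mu_j\ge\langle q\rangle\sqrt{c/w},\qquad|\mu_j|+|\eta_j|\le C\langle q\rangle.
\]
Give a polynomial $\sum h_ly^l$ the submultiplicative norm $\sum|h_l|(B/\langle q\rangle)^l$ with $B=w^{3/2}/\sqrt c$. On polynomials of degree at most $w$, the operator $\partial_y$ has norm at most $\langle q\rangle\sqrt{c/w}$. Hence the inverse of $\mu_0+\mu_p-\partial_y$ has norm at most $C\sqrt w/\langle q\rangle$. The supremum $\beta_p$ of $\langle q\rangle^{p-1}\|n_p\|$ thus satisfies $\beta_0\le C$ and
\[
\beta_p\le C\sqrt w\Big((p+1)B^p+\sum_{a=1}^{p-1}\beta_a\beta_{p-a}+\sum_{a=1}^pB^{a-1}\beta_{p-a}\Big).
\]
By induction, $\beta_p\le w^{A_0(p-1/2)}$ for $1\le p\le w$, with an absolute constant $A_0$.

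Now set $y=0$. Expand $(\NN_++\NN_-)^{-1}$ in a geometric series, whose $p$-linear part has at most $2^p$ terms, and use Cauchy's estimate for $\partial_{k^2}$. It follows that the kernel $\sigma_p$ of the $p$-linear part of the operator in \eqref{resolvent} is bounded by $w^{A_1p}\langle q\rangle^{-2-p}$ at $k=1$. It is homogeneous of degree $-2-p$ in $(k,\eta)$.

Let $\sum\xi_j=0$ and $x_j=x_0+\xi_1+\dots+\xi_j$. By \eqref{resolvent}, $2^{-w}P_{w,p}(\xi)$ is the symmetrization of the coefficient of $z^{w-p}$ in
\[
-\frac1{2\pi}\int_\R\sigma_p(q+zx_0,\dots,q+zx_p)\big|_{k=1}\,dq.
\]
This function does not depend on $x_0$. The set of the $x_j$ has diameter at most $\frac12\sum|\xi_j|$, so we can arrange $|x_j|\le\rho:=\frac14\sum|\xi_j|$. The function is then holomorphic and bounded by $w^{A_1p}$ for $\rho|z|\le1-1/w$. Cauchy's estimate gives (a).
\end{proof}

\begin{proof}[Proof of (b) and (c)]
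Let $\lambda_j$ and $\varphi_j$ be the eigenvalues and normalized eigenfunctions of $-\Delta$. Under an inward normal displacement $v$, Hadamard's formula gives $\delta\lambda_j=\int v(\partial_\perp\varphi_j)^2$. Since $\Pi^*\Pi=\sum_j(\lambda_j+k^2)^{-2}\partial_\perp\varphi_j\otimes\partial_\perp\varphi_j$, we get
\begin{equation}\label{hadamard}
\delta\tr(k^2-\Delta)^{-3}=-\tfrac12\tr\big(v\,\partial_{k^2}^3\NN_+\big).
\end{equation}
By locality we may compute with a boundary piece of the region $y>h(x)$, where $h$ has compact support. There $v\NN_+=\delta h\,(1+h'^2)^{-1}G$, where $G$ maps the boundary value of a solution $u$ to $h'u_x-u_y$. Applying $G$ to the solutions $e^{i\eta x-y\sqrt{k^2+\eta^2}}$, as in \cite{CS}, yields
\[
G\,(1-h\mu+\tfrac12h^2\mu^2)=\mu-h\mu^2+\tfrac12h^2\mu^3+ih'D-ihh'D\mu+O(h^3).
\]
So up to second order in $h$ we have $(1+h'^2)^{-1}G=\mu+\mu h\mu+\mu h\mu h\mu$, apart from terms containing at most one odd power of $\mu$. After a shift of the integration variable, the latter contribute polynomials of degree at most three in the frequencies of $h$ and $\delta h$. They do not affect the weights $w\ge2$. For these weights, the $p$-linear part of $\tr(k^2-\Delta)^{-3}$ with $p=2,3$ is therefore that of $-\frac1{2p}\tr\partial_{k^2}^3(h\mu)^p$.

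From now on let $\mu(q)=\sqrt{1+q^2}$. For $m\ge p+2$ let $J_m(x_1,\dots,x_p)$ be the integral over $q\in\R$ of the coefficient of $z^m$ in $\prod_j\mu(q+zx_j)$. It is invariant under a common translation of the $x_j$. Since $\kappa=h''+O(h^3)$, a comparison with \eqref{resolvent} gives, with $\gamma_w=2^w(w-1)/(4\pi)$,
\begin{equation}\label{explicit}
c_w=\frac{\gamma_w}2J_{w+2}(0,1),\qquad
P_{w,3}(\xi)=-\frac{\gamma_w}3\,\frac{J_{w+3}(0,\xi_1,\xi_1+\xi_2)}{(\xi_1\xi_2\xi_3)^2}.
\end{equation}

The Fourier transform of $\mu''$ is $2|t|K_1(|t|)\ge2e^{-|t|}$, where $K_1$ is the modified Bessel function. For even $w$, Plancherel's theorem gives
\[
|J_{w+2}(0,1)|=\frac{\|\mu^{(w/2+1)}\|_2^2}{(w+2)!}\ge\frac4\pi\,\frac{(w-2)!}{2^{w-1}(w+2)!}.
\]
Next, $\mu(q+x)\mu(q-x)=\mu^2+x^2(2\mu^{-2}-1)+O(x^4)$. The polynomials $\mu^2$ and $1$ do not contribute to $J_{w+3}(-x,x,1)$, and $\mu^{-2}$ has Fourier transform $\pi e^{-|t|}$. For odd $w$ we find
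\[
|d_w|=\frac{\gamma_w}{6\,(w+1)!}\Big|\int\mu^{-2}\mu^{(w+1)}dq\Big|\ge\frac{\gamma_w}{3}\,\frac{(w-1)!}{2^w(w+1)!}.
\]
This proves (b).

Finally, consider $\sum_{m\ge5}J_m(-\frac32,-\frac12,\frac32)z^m$. It converges for $|z|<\frac23$. At $z=\frac23i\tau$ with $0<\tau<1$ it equals the integral of
\[
\sqrt{q^2+(1-\tau)^2}\,\sqrt{q^2+(1+\tau)^2}\;\mu(q-i\tau/3)
\]
minus its Taylor polynomial of degree four in $\tau$. The last two factors are smooth and nonzero at $(q,\tau)=(0,1)$. Hence the second derivative of the integral diverges logarithmically as $\tau\to1$. The radius of convergence is thus $\frac23$, and (c) follows from \eqref{explicit}.
\end{proof}

\textbf{Remark.} For $w=2,3$, formula \eqref{explicit} gives $a_2=\frac1{256\sqrt\pi}\int\kappa^2$ and $a_3=\frac1{315\pi}\int\kappa^3$, in agreement with \cite{SW}.
\medskip

Among $p$ numbers with sum zero, the two largest moduli differ by a factor less than $p$. So (a) implies
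\begin{equation}\label{fixed}
|I_{w,p}|\le C_w\|\kappa^{(r)}\|_2^2\Big(\sum_\xi|\hat\kappa(\xi)|\Big)^{p-2},\qquad r=\frac{w-p}2.
\end{equation}
Together with (b) this recovers the following result of \cite{Mel}.

\begin{corollary}\label{melrose}
Let $m\ge2$. Consider a family in $\OO$ for which the number of boundary curves is bounded, their lengths are bounded above and below, and $\kappa$ is bounded in $H^{m-1}$. On this family, $\|\kappa^{(m)}\|_2^2=I_{2m+2}/c_{2m+2}+O(1)$.
\end{corollary}

\section{Generic domains}\label{Generic}

In this section we specify the residual set to which our theorems apply.

Let $\OO_j$ be the set of all $\Omega\in\OO$ which lie in the disc of radius $j$ about the origin, have perimeter at most $j$, satisfy $|\kappa|+|\kappa'|\le j$, and whose boundary has normal injectivity radius at least $1/j$. These sets exhaust $\OO$.

\begin{definition}[Typical domain]
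A domain $\Omega$ is \emph{typical} if it has the following properties.
\begin{itemize}
\item[(T1)] Let $j\ge1$, let $\tO\in\OO_j$ be a mate of $\Omega$, and let $\mathcal V$ be a neighborhood of $\tO$. Then every domain close enough to $\Omega$ has a mate in $\mathcal V\cap\OO_j$. The same holds with isospectral sets in place of mates.
\item[(T2)] At each boundary point at most one of $\kappa,\kappa',\kappa'',\kappa'''$ vanishes, and $(|\kappa|,|\kappa'|,|\kappa''|,|\kappa'''|)$ is injective on $\partial\Omega$.
\item[(T3)] The map $(\kappa,\kappa'')$ takes equal values on at most countably many pairs of distinct points.
\item[(T4)] No arc of a boundary curve is congruent to an arc parallel to another boundary curve.
\end{itemize}
\end{definition}

\begin{proposition}\label{residual}
The typical domains are residual in the space of domains.
\end{proposition}

\begin{proof}
Let $\Phi_j(\Omega)$ be the set of mates of $\Omega$ in $\OO_j$. Suppose $\Omega_n\to\Omega$ and $\tO_n\in\Phi_j(\Omega_n)$. By Corollary~\ref{melrose} and induction, the curvatures of the $\tO_n$ are bounded in every Sobolev space. Hence a subsequence converges to an element of $\Phi_j(\Omega)$. So $\Phi_j$ is upper semicontinuous with compact values. Fort's theorem \cite{For} states that an upper semicontinuous map into the compact subsets of a metric space is lower semicontinuous on a residual set. (To allow empty values, add an isolated point to every value.) The same argument applies to isospectral sets. Intersecting over $j$ gives (T1).

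The other properties follow from the multijet transversality theorem \cite[Chapter~II, Theorem~4.13]{GG}. Property (T2) excludes conditions of codimension two at one point and of codimension four at two points. Property (T3) concerns a condition of codimension two at two points. For (T4), regard $1/\kappa$ as a function of the tangent angle. Passing to a parallel curve changes it by a constant and possibly a sign, so the moduli of its first three derivatives are preserved. Their equality at two points is a condition of codimension three.
\end{proof}

\section{Three waves on the boundary}\label{Waves}

In this section we add three waves to the curvature of a domain and show that every mate has to reproduce them. This is the main technical part of the paper.

Fix a domain $\Omega_0$ whose curvature $\kappa_0$ is a trigonometric polynomial on each boundary curve, and an integer $N\ge100$. Let $A_1,A_2$ be nonzero real trigonometric polynomials on one boundary curve, of length $L$, extended by zero to the others. Put $A_3=A_1A_2$. For large $\Lambda\in\frac{2\pi}L\Z$ set
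\[
\eps=1/\Lambda,\qquad\alpha_1=\eps^{10N},\qquad\alpha_2=\eps^{19N},\qquad\alpha_3=\eps^{-3/4}\alpha_1\alpha_2.
\]
Let $\Omega_\Lambda$ be the domain with curvature
\[
\kappa=\kappa_0+v_\Lambda+2\Lambda\sum_{n=1}^3\alpha_nA_n\cos(n\Lambda s),
\]
where $v_\Lambda\to0$ is the closing term. With $M=10N-1$, the function $\kappa$ is bounded in $H^M$ and tends to $\kappa_0$ in $C^{M-1}$.

\begin{theorem}[Transfer of envelopes]\label{transfer}
There is a real number $C_N$, depending only on $N$, with the following property. Let $j$ be fixed, and for all large $\Lambda$ let $\tO_\Lambda\in\OO_j$ be a mate of $\Omega_\Lambda$. Then, along a sequence $\Lambda\to\infty$, there are nonnegative $H^1$ functions $u_1,u_2$ on $\partial\tO_\Lambda$ such that
\begin{align}
\int u_n^2&=\int A_n^2+o(1),&&n=1,2,\label{mass}\\
\int\tk\,u_n^2&=\int\kappa_0A_n^2+o(1),&&n=1,2,\label{mean}\\
\int u_1^2u_2^2&\ge\int A_1^2A_2^2-o(1),\label{overlap}\\
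\int\big(u_1'^2+C_N\tk^2u_1^2\big)&\le\int\big(A_1'^2+C_N\kappa_0^2A_1^2\big)+o(1).\label{energy}
\end{align}
\end{theorem}

The proof occupies the rest of the section. Throughout, $f$ stands for either of the functions $\eps\kappa$ and $\eps\tk$, and \emph{frequency} means the rescaled frequency $\omega=\eps\xi$. Thus $\eps^wI_{w,p}$ is the multilinear form with symbol $P_{w,p}(\omega)$ evaluated at $f$. Constants do not depend on $\Lambda$, $m$ or $w$. We write $X\lesssim Y$ or $X=O^*(Y)$ if $|X|\le C(\log\Lambda)^CY$.
\medskip

\textbf{Norms.} Let
\[
\|f\|_m=\eps^m\|f^{(m)}\|_{L^2},\qquad|f|_m=\sum|\omega|^m|\hat f|.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{wiener}
|f|_r\le C\Lambda^{1/2}\big(\|f\|_r+\|f\|_{r+1}\big).
\end{equation}
Let $[g_1,\dots,g_a]_r$ be the $\ell^2$ norm of $|\omega|^r\,(|\hat g_1|*\dots*|\hat g_a|)$. By the multinomial theorem and Young's inequality,
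\begin{equation}\label{young}
[g_1,\dots,g_a]_r\le C\sum_{r_1+\dots+r_a=r}\frac{r!}{r_1!\cdots r_a!}\,\|g_1\|_{r_1}|g_2|_{r_2}\cdots|g_a|_{r_a}.
\end{equation}
In each summand the norm $\|\cdot\|$ may be placed on any one factor. We always place it on a factor with the largest $r_i$.
\medskip

\textbf{Sizes.} Put
\[
H_m=\alpha_1+\alpha_22^m+\alpha_33^m,\qquad R_m=\eps H_m+\eps^{1/4}\alpha_33^m.
\]
Let $m_1=M+2$, and let $m_2$ and $m_3$ be the integers nearest to $20N\log\Lambda$ and $30N\log\Lambda$. For $m=m_n$, the $n$-th summand of $H_m$ exceeds the other two by a factor of at least $\Lambda^N$.

Let $l\ge2$, $n_1,\dots,n_l\in\{1,2,3\}$ and $r\le m_3+6$. We claim that
\begin{equation}\label{sizes}
\Lambda^{(l-1)/2}\alpha_{n_1}\cdots\alpha_{n_l}(n_1+\dots+n_l)^r\le\eps^lH_r,
\end{equation}
except for the tuples $(1,2)$ and $(2,1)$, for which the left hand side equals $\eps^{1/4}\alpha_33^r$. For $(1,1)$ and $(1,1,1)$ this follows from $\alpha_1^2=\eps^N\alpha_2$. Otherwise $\sigma=\sum n_i\ge4$. As $\alpha_n\le\eps^{9.5Nn}$, the quotient of $\alpha_{n_1}\cdots\alpha_{n_l}\sigma^r$ by $\alpha_33^r$ is at most
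\[
\sigma^7\Lambda^{N(29-9.5\sigma+30\log(\sigma/3))}\le\sigma^7\Lambda^{-0.09N\sigma}.
\]
This proves the claim, since $N\ge100$ and $l\le\sigma$.

\begin{lemma}\label{apriori}
We have $\|f\|_m\le C\eps^{m+1}$ for $m\le M$ and $\|f\|_m\le CH_m$ for $M\le m\le m_3+6$. For $m_1\le m\le m_3+6$,
\begin{align}
\eps^wI_w&=c_w\|f\|_m^2+O^*(R_m^2),&&w=2m+2,\label{even}\\
\eps^wI_w&=\eps^wI_{w,3}+O^*(\eps^{1/2}R_m^2),&&w=2m+3.\label{odd}
\end{align}
In particular, in this range
\begin{equation}\label{moments}
\|\eps\tk\|_m^2=\|\eps\kappa\|_m^2+O^*(R_m^2).
\end{equation}
\end{lemma}

\begin{proof}
For $\eps\kappa$ the bounds on the norms are clear. By Corollary~\ref{melrose}, $\tk$ is bounded in $H^M$ and is $O(\Lambda)$ in $H^{M+1}$. This gives the bounds for $m<m_1$.

We continue by induction. Let $m\ge m_1$ and suppose that $\|f\|_r\le C_1H_r$ for $M\le r<m$, where $C_1$ is at least twice the constant which works for $\eps\kappa$. We have $|f|_r\le C\eps^{r+1}$ for $r<M$ by the bound in $H^M$, and $|f|_r\le C\Lambda^{1/2}H_r$ for $M\le r<m-1$ by \eqref{wiener}. Put $\alpha_0=\omega_0=\eps$ and $\omega_n=n$ for $n=1,2,3$. For $r<m$ and $a\le w$ factors, \eqref{young} gives
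\[
[f,\dots,f]_r\le C^a\sum_{n_1,\dots,n_a=0}^3\Lambda^{\max(l-1,0)/2}\,\alpha_{n_1}\cdots\alpha_{n_a}(\omega_{n_1}+\dots+\omega_{n_a})^r,
\]
where $l$ is the number of nonzero $n_i$. If $l\ge1$, omitting the summands $\omega_0$ changes the last factor by at most $(1+w\eps)^w\le2$. With \eqref{sizes} we obtain
\begin{equation}\label{bracket}
[f,\dots,f]_r\le C^a\big(\eps^{a-2}R_m+\eps^{a+r}w^r\big).
\end{equation}

If frequencies have sum zero, then half the sum of their moduli equals the sum of the positive ones, and also the modulus of the sum of the others. So Theorem~\ref{structure}(a) and the Cauchy--Schwarz inequality bound $\eps^w|I_{w,p}|$ by $w^{Cp}$ times a product of two brackets as in \eqref{bracket}. These have $r=(w-p)/2$ and $p$ factors in total. For $p\ge4$ we have $r<m$. Moreover $(\eps w^C)^{m+1}\le\eps\alpha_1\le R_m$, because $m\ge M+2$. Therefore
\[
\eps^w|I_{w,p}|\le w^{Cp}\eps^{(p-4)/2}R_m^2+(\eps w^C)^w,\qquad4\le p\le w.
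\]
Summing over $p\equiv w$ modulo $2$ gives \eqref{even} and \eqref{odd}. Then \eqref{moments} follows from Theorem~\ref{structure}(b). Since $R_m\le2\eps^{1/4}H_m$, it implies $\|\eps\tk\|_m\le C_1H_m$ for $\Lambda$ beyond a threshold independent of $m$. This completes the induction.
\end{proof}

Let $\delta=\eps^{1/8}$. For $n=0,1,2,3$ let $f_n$ be the part of $f$ with $\big||\omega|-n\big|\le\delta$. Put $g=f-f_1-f_2-f_3$, so that $f_0$ is part of $g$. For $n\ge1$ write
\[
f_n=2\alpha_n\re z_n,
\]
where $z_n$ has only positive frequencies. For $f=\eps\kappa$ we have $z_n=A_ne^{in\Lambda s}$.

\begin{lemma}\label{bands}
For $m_1\le m\le m_3$ we have $\|g\|_m\lesssim R_m/\delta\lesssim\delta H_m$. Moreover,
\[
|f_1|_0\lesssim\alpha_1,\qquad\int|z_n|^2=\int A_n^2+o(1)\quad(n=1,2,3),
\]
and $\|f-f_0\|_r+|f-f_0|_r\le\eps^{8N}$ for $r<m_1$.
\end{lemma}

\begin{proof}
Let $Q(\omega)=(\omega^2-1)(\omega^2-4)(\omega^2-9)$. The number $\|Q(\eps D)f\|_m^2$ is a fixed linear combination of $\|f\|_m^2,\dots,\|f\|_{m+6}^2$, and it is $O(\eps^2H_m^2)$ for $f=\eps\kappa$. By \eqref{moments} we get $\|Q(\eps D)f\|_m\lesssim R_m$ for both choices of $f$. This gives the bound for $g$.

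The bound for $\|f\|_{m_n}$ shows $\|f_n\|_0\le C\alpha_n$. Consequently
\[
\|f\|_{m_n}^2=\alpha_n^2n^{2m_n}\Big(2\int|z_n|^2+o(1)\Big),
\]
and \eqref{moments} identifies $\int|z_n|^2$. The estimate for $Q(\eps D)f$ with $m=m_1$ gives $\|(D-\Lambda)z_1\|_{L^2}\lesssim1$, whence $|f_1|_0\lesssim\alpha_1$. The last claim follows from \eqref{wiener}, as $\|f-f_0\|_r\le C\delta^{-M}\alpha_1$ for $r\le m_1$.
\end{proof}

We now evaluate the invariants of odd weight.

\begin{lemma}\label{cubic}
For $m_1\le m\le m_3$ and $w=2m+3$,
\[
\eps^wI_w=3d_w\sum_{n=1}^3n^{2m}\int f_0f_n^2+6b_w\int f_1f_2f_3+O^*\big(\delta H_m(\eps H_m+\alpha_1\alpha_23^m)\big).
\]
\end{lemma}

\begin{proof}
The error in \eqref{odd} is admissible, so we only consider $I_{w,3}$. In a triple of frequencies with sum zero, call one of largest modulus the \emph{top}. By Theorem~\ref{structure}(a), the triples whose top belongs to a part $\varphi$ of $f$ and whose other members belong to parts $\psi$ and $\chi$ contribute $O^*(\|\varphi\|_m[\psi,\chi]_m)$. By Markov's inequality for polynomials, $P_{w,3}$ varies by $O^*(\delta n^{2m})$ within distance $C\delta$ of a triple whose top has modulus $n\in\{1,2,3\}$.

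\emph{Triples containing a frequency of $f_0$.} Let $|\omega|\le\delta$. Then $|\omega+\omega'|^m$ is at most $2|\omega'|^m$ if $|\omega'|\ge\frac12$, and at most $C(|\omega|^M+|\omega'|^M)$ otherwise. Hence $[f_0,f]_m\le C\eps H_m$. So the triples with top in $g$ contribute $O^*(\delta\eps H_m^2)$. Those with top in some $f_n$, $n\ge1$, and third member in $g$ contribute $O^*(|f_0|_0\|f_n\|_m\|g\|_m)$, which has the same bound. In the remaining triples two members belong to the same $f_n$. Replacing the symbol by $d_wn^{2m}$ gives the first term.

\emph{All other triples.} Here $\psi$ and $\chi$ are among $f_1,f_2,f_3,g-f_0$. We apply \eqref{young}. By the last claim of Lemma~\ref{bands}, the summands in which some $r_i$ is less than $m_1$ add up to $O^*(\eps^2H_m)$. In the other summands we use \eqref{wiener} together with
\[
\|f_n\|_r\le C\alpha_nn^r,\qquad\|g\|_r\lesssim\eps^{7/8}(\alpha_1+\alpha_22^r)+\alpha_33^r.
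\]
By \eqref{sizes} this yields
\[
[\psi,\chi]_m\lesssim\eps^2H_m+\eps^{3/8}\alpha_1\alpha_23^m\qquad\text{unless }\{\psi,\chi\}=\{f_1,f_2\}.
\]
Finally, $[f_1,f_2]_m\le C3^m|f_1|_0\|f_2\|_0\lesssim\alpha_1\alpha_23^m$. For this pair a top in $g$ gives an admissible error. If the top is in $f_3$, replacing the symbol by $b_w$ gives the second term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
By Theorem~\ref{structure}(c) we can choose a sequence $\Lambda\to\infty$ such that $|b_w|\ge3^w\Lambda^{-o(1)}$ for $w=2m_3+3$. Let $z_n$ belong to $f=\eps\tk$ and put $u_n=|z_n|$. Then \eqref{mass} is contained in Lemma~\ref{bands}.

We apply Lemma~\ref{cubic} to both choices of $f$ and compare. Note that $(f-f_0)/\eps\to0$ uniformly. For $m=m_n$ with $n=1,2$, we divide by $d_w\eps\alpha_n^2n^{2m}$. By Theorem~\ref{structure}(b), all terms but the $n$-th summand of the first sum tend to zero. This gives \eqref{mean}.

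For $m=m_3$ we divide by $b_w\alpha_1\alpha_2\alpha_3$, which has modulus at least $\eps^{3/4+o(1)}H_m^2$. Now only the second term survives, and we get
\[
\re\int z_1z_2\overline{z_3}=\int A_1^2A_2^2+o(1).
\]
As $\int|z_3|^2$ has the same limit, the Cauchy--Schwarz inequality gives \eqref{overlap}.

For \eqref{energy} let $m=m_1+1$ and $w\in\{2m+2,2m+4,2m+6\}$. These weights do not depend on $\Lambda$. By \eqref{fixed}, the terms $\eps^wI_{w,p}$ with $p\ge6$ are $O(\eps^4\alpha_1^2+\eps^w)=o(\eps^2\alpha_1^2)$. For $p=4$ and $r=(w-4)/2$ we have
\[
\|f\|_r=O(\alpha_1),\quad\|f-f_1\|_r=o(\alpha_1),\quad|f|_0=O(\eps),\quad|f-f_0|_0=o(\eps).
\]
By the argument for \eqref{fixed}, only those quadruples matter whose two largest frequencies belong to $f_1$ and whose other two belong to $f_0$. Thus
\[
\eps^wI_w=c_w\|f\|_{w/2-1}^2+6P_{w,4}(0,0,1,-1)\int f_0^2f_1^2+o(\eps^2\alpha_1^2).
\]
Divide by $c_w$ and combine the three weights with coefficients $1,-2,1$. For a suitable $C_N$ we find that
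\[
\|((\eps D)^2-1)f\|_m^2+4C_N\int f_0^2f_1^2
\]
is the same for both choices of $f$, up to $o(\eps^2\alpha_1^2)$. The first term is at least $(8+o(1))\eps^2\alpha_1^2\|(D-\Lambda)z_1\|_{L^2}^2$. For $f=\eps\kappa$ it equals $8\eps^2\alpha_1^2(\int A_1'^2+o(1))$. Since $|u_1'|\le|(D-\Lambda)z_1|$ almost everywhere, \eqref{energy} follows.
\end{proof}

\section{Reading off the curvature}\label{Reading}

In this section we choose the envelopes so that the inequalities of Theorem~\ref{transfer} leave almost no freedom. The second envelope will be a point mass. The first will be an extremal function for the embedding of $H^1$ into $L^\infty$.

\begin{lemma}\label{extremal}
Let $\Sigma$ and $\widetilde\Sigma$ be finite disjoint unions of circles, carrying $C^3$ functions $\kappa$ and $\tk$. Let $x\in\Sigma$, $C_*\in\R$ and $\ell>0$, and put $e=\exp(-\dist(\cdot,x)/\ell)$, with $e=0$ on the other circles. Suppose that a function $0\le u\in H^1(\widetilde\Sigma)$ and a probability measure $\nu$ on $\widetilde\Sigma$ satisfy
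\begin{gather*}
\int u^2=\int e^2,\quad\int\tk u^2=\int\kappa e^2,\quad\int\tk\,d\nu=\kappa(x),\quad\int u^2d\nu\ge1,\\
\int(u'^2+C_*\tk^2u^2)\le\int(e'^2+C_*\kappa^2e^2).
\end{gather*}
If $\ell\le1/C$, then at a maximum point $y$ of $u$ we have
\[
|\tk(y)-\kappa(x)|+|\tk''(y)-\kappa''(x)|\le C\ell.
\]
Here $C$ depends only on $C_*$, on bounds for the $C^3$ norms, and on a lower bound for the lengths of the circles.
\end{lemma}

\begin{proof}
The hypotheses are unchanged if the same constant is subtracted from $\kappa$ and $\tk$. So let $\kappa(x)=0$. Put
\[
\EE(\varphi)=\frac12\int(\ell\varphi'^2+\varphi^2/\ell),\qquad\tilde e=\exp(-\dist(\cdot,y)/\ell).
\]
Up to errors which are exponentially small in $1/\ell$, we have $\EE(e)=\EE(\tilde e)=1$ and $\int e^2=\ell$, and $\tilde e$ represents the evaluation at $y$ with respect to $\EE$. Write $u=b\tilde e+r$ with $b=u(y)\ge1$, and put
\[
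\tau=b^2-1+\EE(r)+\ell^4.
\]
As $r(y)=0$, we have $\EE(u)=b^2+\EE(r)$ up to such an error. The last hypothesis gives
\begin{equation}\label{deficit}
\tau\le C\ell^4+C\ell\int\tk^2u^2,
\end{equation}
and in particular $\tau\le C\ell^2$.

We have $\int r^2\le2\ell\tau$. Taylor expansion in the identity $\int\tk u^2=\int\kappa e^2$ therefore yields
\begin{equation}\label{taylor}
\tk(y)+\frac{\ell^2}4\tk''(y)=\frac{\ell^2}4\kappa''(x)+O(\ell\sqrt\tau+\tau).
\end{equation}
Hence $\tk(y)=O(\ell^2)$, and then $\int\tk^2u^2\le C(\ell^3+\ell\tau)$. Inserting this into \eqref{deficit} improves the bound to $\tau\le C\ell^4$.

Let $\rho=\min(\dist(\cdot,y)/\ell,1)$. Then $|r|\le C\sqrt{\tau\rho}$ and $\tilde e\le1-\rho/2$, so that $u\le b-\rho/4+C\tau$. From $1\le b\int u\,d\nu$ we infer $\int\rho\,d\nu\le C\tau$. Since $|\tk-\tk(y)|\le C\rho$ and $\int\tk\,d\nu=0$, it follows that $\tk(y)=O(\ell^4)$. Now \eqref{taylor} gives the claim.
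\end{proof}

\begin{proposition}\label{jets}
Let $\Omega$ be typical and let $\tO$ be a mate. For every $x\in\partial\Omega$ there is $y\in\partial\tO$ with $\tk(y)=\kappa(x)$ and $\tk''(y)=\kappa''(x)$.
\end{proposition}

\begin{proof}
Let $S\subset\R^2$ be the image of $(\tk,\tk'')$, and let $\eta>0$. Choose a neighborhood $\mathcal V$ of $\tO$ on which the curvatures are bounded in $C^4$ and the corresponding images lie within distance $\eta$ of $S$. By (T1) there are $j$ and an open neighborhood $\mathcal U$ of $\Omega$ such that each domain in $\mathcal U$ has a mate in $\mathcal V\cap\OO_j$.

Choose $\Omega_0\in\mathcal U$ as in Section~\ref{Waves}, with a boundary point $x_0$ at which $(\kappa_0,\kappa_0'')$ is within $\eta$ of $(\kappa,\kappa'')(x)$. Fix $N$ so large that, for any $A_1,A_2$, we have $\Omega_\Lambda\in\mathcal U$ for large $\Lambda$.

We apply Theorem~\ref{transfer} and let $\Lambda\to\infty$. Afterwards we let $A_1$ tend to $\exp(-\dist(\cdot,x_0)/\ell)$ in $H^1$, and $A_2^2\,ds$ to the unit mass at $x_0$. In both limits we pass to subsequences along which the following converge: the lengths of the boundary curves of the mates, their curvatures in $C^3$, the functions $u_1$ weakly in $H^1$ and uniformly, and the measures $u_2^2\,ds$ weakly. The limits satisfy the hypotheses of Lemma~\ref{extremal} with $C_*=C_N$ and with bounds independent of $\ell$. Hence $(\kappa,\kappa'')(x)$ has distance at most $2\eta+C\ell$ from $S$. Let first $\ell\to0$ and then $\eta\to0$.
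\end{proof}

\section{Short time diffusion determines the generic drum}\label{Diffusion}

In this section we compare the first derivatives of the curvatures as well, and then reconstruct the boundary.

On an arc where $\kappa'\ne0$ we can write $\kappa''=F(\kappa)$. We call such a function $F$ a \emph{branch}. Over a small neighborhood of a regular value of $\kappa$ there are finitely many branches. Note that two smooth functions agree to infinite order at all but countably many of the points where they agree.

\begin{proposition}\label{slopes}
In Proposition~\ref{jets}, suppose that $\kappa(x)$ is a regular value of $\kappa$ and of $\tk$. Then $y$ can be chosen such that also $|\tk'(y)|\le|\kappa'(x)|$.
\end{proposition}

\begin{proof}
Assume the contrary. By compactness there are an arc $J$ around $x$ and a number $\sigma>1$ such that the following holds for all pairs $(\Omega_1,\tO_1)$ near $(\Omega,\tO)$. Over the interval $\kappa_1(J)$, the derivatives of $\kappa_1$ and $\tk_1$ are bounded away from zero. Moreover, if $x_1\in J$ and $(\tk_1,\tk_1'')(y_1)=(\kappa_1,\kappa_1'')(x_1)$, then $|\tk_1'(y_1)|\ge\sigma|\kappa_1'(x_1)|$.

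Let $\chi\neq0$ be smooth and supported in $J$. Add $\Lambda^{-N-1}(\chi\sin\Lambda s)'$ and the closing term to $\kappa$. Approximate the result by a typical domain $\Omega_1$, with an error in the curvature which tends to zero in $C^{N+1}$ as $\Lambda\to\infty$. If first $N$ and then $\Lambda$ is large, (T1) provides a mate $\tO_1$ of $\Omega_1$ such that the pair is as above. By Corollary~\ref{melrose}, both curvatures are bounded in $H^N$, and
\begin{equation}\label{budget}
\|\tk_1^{(N+1)}\|_{L^2}=\|\kappa_1^{(N+1)}\|_{L^2(J)}+O(1)\longrightarrow\infty.
\end{equation}

For the branch $F$ belonging to $J$, the chain rule shows that
\[
(\kappa_1')^{N-1}F^{(N-1)}(\kappa_1)-\kappa_1^{(N+1)}
\]
is bounded in $L^2(J)$. The same holds for the branches of $\tk_1$ over $\kappa_1(J)$. By Proposition~\ref{jets} for $\Omega_1$, at almost every point $F$ agrees to infinite order with one of the latter branches. Changing variables from $J$ to the corresponding arcs of $\partial\tO_1$, we obtain
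\[
\|\kappa_1^{(N+1)}\|_{L^2(J)}\le\sigma^{-N+3/2}\|\tk_1^{(N+1)}\|_{L^2}+O(1).
\]
This contradicts \eqref{budget}.
\end{proof}

\begin{theorem}[Heat invariants determine the boundary curves]\label{main-invariants}
Let $\Omega$ be a typical domain with boundary curves $\Gamma_1,\dots,\Gamma_h$, and let $\tO\in\OO$ have the same heat invariants. Then there are rigid motions $\theta_1,\dots,\theta_h$ such that the boundary curves of $\tO$ are $\theta_1\Gamma_1,\dots,\theta_h\Gamma_h$ and $\tk\circ\theta_i=\kappa$ on $\Gamma_i$. In particular, $\tO$ is connected.
\end{theorem}

\begin{proof}
By Sard's theorem and (T3), almost every $c\in\R$ is a regular value of $\kappa$ and $\tk$ such that $\kappa''$ is injective on $\kappa^{-1}(c)$. For these $c$, Proposition~\ref{slopes} gives an injection $x\mapsto y$ from $\kappa^{-1}(c)$ to $\tk^{-1}(c)$. By (T2), $\kappa$ has finitely many critical points. Hence
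\[
|\partial\Omega|=\int\sum_{\kappa(x)=c}\frac{dc}{|\kappa'(x)|}\le\int\sum_{\tk(y)=c}\frac{dc}{|\tk'(y)|}=|\{\tk'\ne0\}|\le|\partial\tO|.
\]
The perimeters agree, so equality holds throughout. Thus $\tk'\neq0$ almost everywhere, and for almost every $c$ the injection is a bijection with $|\tk'(y)|=|\kappa'(x)|$. After discarding countably many $c$, the branches at $x$ and $y$ also have the same derivative. This derivative is $\kappa'''/\kappa'$.

Put $T=(\kappa,\kappa',\kappa'',\kappa''')$ and $T^-=(\kappa,-\kappa',\kappa'',-\kappa''')$. We have shown that $\widetilde T$ maps almost every point of $\partial\tO$, and hence every point, into $T(\partial\Omega)\cup T^-(\partial\Omega)$. By (T2) this set consists of $2h$ disjoint embedded circles. So each boundary curve $\widetilde\Gamma$ of $\tO$, suitably oriented, admits a smooth map $\phi$ to some $\Gamma_i$ with $\widetilde T=T\circ\phi$. Differentiating the first two components gives $\phi'=1$, since $\kappa'$ and $\kappa''$ have no common zero.

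Thus $\phi$ is a covering which preserves arclength and curvature. Both curves have total curvature $\pm2\pi$, so $\phi$ has degree one and is the restriction of a rigid motion. By the bijections above, each $\Gamma_i$ occurs exactly once. Finally, $\tO$ has only one boundary curve of total curvature $2\pi$ and is therefore connected.
\end{proof}

\begin{corollary}\label{simply-connected}
Let $\Omega$ be a typical simply connected domain. Then every $\tO\in\OO$ with the same heat invariants is congruent to $\Omega$.
\end{corollary}

\textbf{Remark.} Neither limitation of the theorem can be removed. Attach two small disjoint bumps to a disc. Moving one of them along the circle changes the domain but no heat invariant, so some genericity is needed. Moving a hole changes no heat invariant either, so the $\theta_i$ need not be equal.

\section{Application to the question of Kac}\label{Holes}

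In this section we show that the full spectrum also fixes the positions of the holes. For $x\in\partial\Omega$ put
\[
K_t^\Omega(x)=\sum_je^{-t\lambda_j}\big(\partial_\perp\varphi_j(x)\big)^2.
\]
By Hadamard's formula, an inward normal displacement $v$ changes $\tr e^{t\Delta}$ to first order by $-t\int vK_t^\Omega$.

\begin{theorem}[The spectrum determines the generic drum]\label{main-spectrum}
Let $\Omega$ belong to the residual set of typical domains. Then every bounded open subset of $\R^2$ with smooth boundary and with the same Dirichlet spectrum as $\Omega$ is congruent to $\Omega$.
\end{theorem}

\begin{proof}
Let $\tO$ be such a set and let $\theta=(\theta_1,\dots,\theta_h)$ be given by Theorem~\ref{main-invariants}. We write $\tO=\Omega^\theta$. By (T2), if a rigid motion maps a point of $\Gamma_k$ to a point of $\Gamma_j$ with contact of infinite order, then $k=j$ and the motion is the identity. In particular, $\theta$ is unique. We have to show that all $\theta_i$ are equal.

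\emph{Step 1.} For $x\in\Gamma_i$ let $E_t(x)=K_t^\Omega(x)-K_t^{\tO}(\theta_ix)$. We claim that the functions $E_t$, $t>0$, span a space of dimension at most $3h$.

Let $\Theta$ be a small compact neighborhood of $\theta$. By (T1), Theorem~\ref{main-invariants} and the uniqueness of $\theta$, every typical $\Omega_1$ near $\Omega$ is isospectral to $\Omega_1^{\theta'}$ for some $\theta'\in\Theta$. By density and compactness this holds for every $\Omega_1$ near $\Omega$.

Suppose that the claim fails. Then there are times $t_a$ and smooth functions $v_b$, $1\le a,b\le3h+1$, for which the matrix $(\int v_bE_{t_a})$ is invertible. Let $\Omega_c$ arise from $\Omega$ by the normal displacement $\sum c_bv_b$. Consider the equations stating that the heat traces of $\Omega_c$ and $\Omega_c^{\theta'}$ agree at all $t_a$. By the implicit function theorem, near $(0,\theta)$ they determine $c\in\R^{3h+1}$ as a smooth function of $\theta'$. As $\Theta$ has dimension $3h$, the values of this function form a null set. This contradicts the previous paragraph.

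It follows that the functions $t\mapsto E_t(x)$, $x\in\partial\Omega$, span a finite dimensional space. Functions with different exponential rates of decay are linearly independent. Hence
\[
\zeta(x)=\liminf_{t\to0}\big(-t\log|E_t(x)|\big)
\]
takes only finitely many values.

\emph{Step 2.} Suppose that the $\theta_i$ are not all equal. Consider the distances $\dist(\Gamma_i,\Gamma_j)$ and $\dist(\theta_i\Gamma_i,\theta_j\Gamma_j)$ for all pairs with $\theta_i\ne\theta_j$. Let the least of them be attained at $x_0\in\Gamma_i$ or at $\theta_ix_0$. We may assume that $\theta_i$ is the identity. Let $Y$ be the union of the $\Gamma_j$ with $\theta_j\neq\theta_i$, and let $\widetilde Y$ be the union of the corresponding curves $\theta_j\Gamma_j$. For $x\in\Gamma_i$ put
\[
r(x)=\dist(x,Y),\qquad\tilde r(x)=\dist(x,\widetilde Y).
\]
Let $\Omega_*\supset\Omega\cup\tO$ be the domain bounded by the remaining curves and, if necessary, by a large circle.

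By minimality, a shortest segment from $x_0$ to $Y\cup\widetilde Y$ is normal to $\Gamma_i$ and lies in $\Omega_*$ apart from $x_0$. For $x$ near $x_0$, every shortest segment from $x$ to $Y\cup\widetilde Y$ is therefore transversal to $\Gamma_i$ and lies in $\Omega_*$ apart from $x$. We compare both $\Omega$ and $\tO$ with $\Omega_*$ by Lemma~\ref{kernel}. This shows $\zeta=\min(r,\tilde r)^2$ at all points near $x_0$ where $r\ne\tilde r$. By Step~1, there is thus an arc near $x_0$ on which $r$ or $\tilde r$ is constant, or on which $r=\tilde r$.

In the first case $Y$ or $\widetilde Y$ contains an arc parallel to $\Gamma_i$, contrary to (T4). In the second case, consider a point $x$ of the arc where $r$ is differentiable. The nearest point of $Y$ is determined by $r(x)$ and $r'(x)$, so it is also the nearest point of $\widetilde Y$. A given point of $Y$ arises from at most countably many $x$, as these are transversal intersections of its normal line with $\Gamma_i$. So $Y\cap\widetilde Y$ is infinite. At an accumulation point, some $\Gamma_j$ and some $\theta_k\Gamma_k\subset\widetilde Y$ have contact of infinite order. Then $\theta_k$ is the identity, which is a contradiction.
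\end{proof}

We can now return to the two notions of equivalence from the introduction.

\begin{corollary}
Let $\Omega$ be typical and $\tO\in\OO$. The following are equivalent:
\begin{itemize}
\item[(i)] A unitary map intertwines the two Dirichlet heat semigroups on $L^2$.
\item[(ii)] An order isomorphism intertwines the two semigroups.
\item[(iii)] The sets $\Omega$ and $\tO$ are congruent.
\end{itemize}
\end{corollary}

\begin{proof}
A congruence induces a unitary order isomorphism. Conversely, any bounded invertible intertwiner preserves the eigenvalues with their multiplicities, so Theorem~\ref{main-spectrum} applies.
\end{proof}

\begin{appendix}
\section{A lemma on heat kernels}

We record a standard comparison in the form used in Section~\ref{Holes}.

\begin{lemma}\label{kernel}
Let $\Omega\subsetneq\Omega_*$ be domains with a common boundary point $x$, and let $r=\dist(x,\Omega_*\setminus\Omega)>0$. Then, as $t\to0$,
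\[
0\le K_t^{\Omega_*}(x)-K_t^\Omega(x)\le e^{-(r^2-o(1))/t}.
\]
Suppose that $r$ is realized by a segment which is transversal to the boundary at $x$ and otherwise lies in $\Omega_*$. Then the difference is also at least $e^{-(r^2+o(1))/t}$.
\end{lemma}

\begin{proof}
The number $K_t(x)$ is the normal derivative of the heat kernel in both variables at $(x,x)$. So the difference is nonnegative by domain monotonicity. By finite propagation speed, the corresponding derivatives of the two kernels of $\cos(s\sqrt{-\Delta})$ agree for $|s|<2r$. They are tempered distributions in $s$, and integration against $(4\pi t)^{-1/2}e^{-s^2/4t}$ gives the upper bound.

Let $p_t$ be the heat kernel of $\Omega_*$. The semigroup property and domain monotonicity give
\[
K_t^{\Omega_*}(x)-K_t^\Omega(x)\ge\int_{\Omega_*\setminus\Omega}\big(\partial_\perp p_{t/2}(x,z)\big)^2dz.
\]
Take a disc of small radius $\varrho$ in $\Omega_*$ which touches the boundary at $x$. For $z'$ in the concentric disc of half the radius and small $t$, the Gaussian lower bound for the Dirichlet heat kernel of a disc \cite{Zha} gives $|\partial_\perp p_{\varrho t}(x,z')|\ge e^{-C\varrho/t}$. Let $z$ range over a small disc in $\Omega_*\setminus\Omega$ within distance $\varrho$ of the endpoint of the segment. Then $z'$ and $z$ are joined in $\Omega_*$ by a path of length $r+O(\varrho)$. Varadhan's formula \cite{Var} states that $-4t\log p_t$ tends to the square of the inner distance, locally uniformly in the interior. Hence
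\[
p_{(1/2-\varrho)t}(z',z)\ge e^{-(r^2+O(\varrho)+o(1))/(2t)}.
\]
We combine the two bounds by the semigroup property and let $\varrho\to0$.
\end{proof}
\end{appendix}

\end{document}
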